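\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\def\C{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\ui{{\underline{i}}}
\def\uj{{\underline{j}}}
\def\ul{{\underline{\lambda}}}
\def\E{\mathsf{E}}
\def\F{\mathsf{F}}
\def\T{\mathsf{T}}
\def\W{\mathsf{W}}
\def\sP{\mathsf{P}}
\def\sC{\mathsf{C}}
\def\sS{\mathsf{S}}
\def\s{\mathsf{s}}
\def\one{\mathbf{1}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
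\def\la{\langle}
\def\ra{\rangle}
\def\Gr{\mathrm{Gr}}
\def\GL{\mathrm{GL}}
\def\IC{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Irr}{Irr}

\begin{document}
\setcounter{tocdepth}{1}

\title[Clasps and noncommutative Schubert varieties]{Clasps and noncommutative Schubert varieties in the affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every affine Schubert variety of type A we attach a sheaf of algebras which categorifies its intersection cohomology, and we prove a decomposition theorem for convolutions of these algebras. The infinite twist on a resolution converges to push-pull along the map to this noncommutative Schubert variety. This settles two conjectures of Cautis. It also expresses $\mathfrak{sl}_m$ link homology, for all $m$ and all colours, as Ext groups of coherent modules on convolution products of Schubert varieties.
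\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The geometric Satake correspondence matches an irreducible representation $V_\lambda$ with a Schubert variety $\overline{\Gr}^\lambda$ in the affine Grassmannian. Cautis and Kamnitzer \cite{CK1,CK2} proposed that the Reshetikhin-Turaev invariants should be categorified by coherent sheaves on convolution products of these varieties. This works well when the varieties are smooth, that is, when the representations are minuscule.

In this paper we carry out the proposal for arbitrary representations of $\mathfrak{sl}_m$. The main point is to find the right category on a singular Schubert variety.

\subsection{Clasps and Schubert varieties}

The category of coherent sheaves on $\overline{\Gr}^\lambda$ is too small. The rank of its Grothendieck group is the number of weights of $V_\lambda$ counted without multiplicity. A resolution $p: Y \to \overline{\Gr}^\lambda$ by a convolution of Grassmannians is too large, since it gives a tensor product of fundamental representations.

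Cautis \cite{C} works on $Y$ and cuts out $V_\lambda$ by a categorified projector, or {\em clasp}. It is a formal infinite complex of kernels, defined as a limit of powers of the full twist. He conjectured that such limits exist as actual kernels on $Y \times Y$, and that for $m=2$ the result is $p^*p_*$ \cite[Conj. 11.6 and 11.8]{C}. For $m>2$ he observed that $p^*p_*$ is wrong already in K-theory, and he suggested that clasps may then have no geometric description.

\subsection{Noncommutative Schubert varieties}

We show that the clasp is always a push-pull functor, once the structure sheaf of $\overline{\Gr}^\lambda$ is replaced by a certain coherent sheaf of algebras $\cA_\lambda$. For symmetric powers, and so for all representations of $\mathfrak{sl}_2$, one can take $\cA_\lambda$ to be the structure sheaf. In general $\cA_\lambda$ behaves like the intersection cohomology sheaf $\IC_\lambda$.
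\begin{center}
\begin{tabular}{|l|l|}
\hline
$\IC_\lambda$ & $\cA_\lambda$ \\
\hline
its cohomology is $V_\lambda$ & its K-theory is $V_\lambda$ \\
stalks on $\Gr^\mu$ have dimension $\dim V_\lambda(\mu)$ & fibres on $\Gr^\mu$ have $\dim V_\lambda(\mu)$ simples \\
$\IC_\lambda * \IC_{\lambda'}$ is a sum of $\IC_\nu$'s & $\cA_\lambda * \cA_{\lambda'}$ is stratified by $\cA_\nu$'s \\
commutativity constraint & braiding by derived equivalences \\
\hline
\end{tabular}
\end{center}

The algebra $\cA_\lambda$ is produced by the twist itself. Locally, $Y$ is derived equivalent to an algebra $B$ over which the negative full twist is right exact. The powers of the twist map to $B$, and their images stabilize to an idempotent ideal. This ideal has the form $BeB$, and $\cA_\lambda$ is obtained from $eBe$.

\subsection{Related work}

The formula $p^*p_*$ was known for two strands and $m=2$ \cite[Prop. 6.8]{C1}. A bounded relative is Bezrukavnikov's identification of the structure sheaf of the Steinberg variety with the big tilting object \cite{B}. Infinite twists were introduced by Rozansky \cite{Roz}, and the estimates in section \ref{sec:twists} adapt the convergence argument of \cite[Sect. 5]{C}.

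Projectors of the shape $Be \otimes^L_{eBe} eB$, with $B$ finite dimensional, occur in work of Frenkel, Stroppel and Sussan \cite{FSS} and of Webster \cite{W1}. The relation between idempotent ideals and connective idempotent algebras is studied in general by Hebestreit and Scholze \cite{HS}.

Our main outside input is the noncommutative Springer resolution of Bezrukavnikov and Mirkovi\'c \cite{BM}. The corresponding t-structures on convolution varieties were studied by Cautis and Koppensteiner \cite{CKo}, and noncommutative resolutions of affine Schubert varieties of type A by Dumanski and Krylov \cite{DK}. Link homology for minuscule representations has been related to resolved slices by Aganagic \cite{A} and Webster \cite{W2}. Unlike these resolutions, $\cA_\lambda$ retains only the summand $V_\lambda$.

\section{Statements of results}

\subsection{Varieties}

We work over $\C$ and fix $m$. Dominant weights are partitions with at most $m$ rows, ordered by dominance. We write $V_\lambda$ for the irreducible $U_q(\mathfrak{gl}_m)$-module, $M(\mu)$ for a weight space of a module $M$, and $V_\ul = V_{\lambda^1} \otimes \dots \otimes V_{\lambda^r}$.

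Let $L_0 = \C[z]^m$. Consider the following varieties of chains of $\C[z]$-submodules of $\C[z,z^{-1}]^m$:
\begin{align*}
X(\ul) &= \{L_0 = L^0 \subset \dots \subset L^r : z \text{ has Jordan type} \le \lambda^s \text{ on } L^s/L^{s-1}\}, \\
Y(\ui) &= \{L_0 \subset \dots \subset L_N : zL_k \subset L_{k-1}, \ \dim L_k/L_{k-1} = i_k\}.
\end{align*}
Thus $X(\lambda) = \overline{\Gr}^\lambda$, and $X(\ul)$ is a convolution product of Schubert varieties.

Cut the sequence $\ui$ into consecutive {\em blocks}, and let $\lambda^s$ be the partition whose column lengths are the entries of block $s$. Forgetting the lattices inside the blocks gives a resolution $p: Y(\ui) \to X(\ul)$.

All derived categories are coherent and equivariant for the loop rotation $\C^\times$, unless stated otherwise. The equivariant shift is $\{1\}$, and $\la 1 \ra = [1]\{-1\}$. Ext groups are summed over all equivariant shifts. We write $K(\cdot)$ for the Grothendieck group tensored with $\C(q)$.

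\subsection{Twists}

We use the kernels $\E_k^{(r)}, \F_k^{(r)}$ of \cite[Sect. 8.3]{C}. Here $\E_k$ changes $(i_k,i_{k+1})$ to $(i_k-1,i_{k+1}+1)$. We write $\T_k$ for the convolution of the Rickard complex, which is the invertible kernel denoted $C(\T_k)$ in \cite[Sect. 11.2]{C}. The identity kernel is $\one$.

Let $\Theta$ be the product of the {\em inverse} full twists on the blocks. There is a map $u: \one \to \Theta^{-1}$ \cite[Sect. 5.2]{C}, recalled in Lemma \ref{lem:cone}. Taking left adjoints gives $\theta: \Theta \to \one$.

\subsection{Statements of results} $ $ \\
\noindent{\bf Result \#1.} For a single block we construct a vector bundle $\cT$ on $Y(\ui)$, equivariant for $\GL_m[[z]] \rtimes \C^\times$, and we put $\cA_\lambda = Rp_* \cE nd(\cT)$. For several blocks, $\cT$ and $\cA_\ul$ denote the twisted exterior products. We write $D^-(\cA_\ul)$ for the derived category of coherent right $\cA_\ul$-modules, and
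$$\pi_* = Rp_* \mathcal{H}om(\cT,-): D^-(Y(\ui)) \to D^-(\cA_\ul).$$
Its left adjoint is denoted $\pi^*$.

\begin{Theorem}\label{thm:1}
The complex $\cA_\lambda$ is a Cohen-Macaulay sheaf of algebras. Up to Morita equivalence it depends only on $\lambda$. Moreover:
\begin{enumerate}
\item the fibre of $\cA_\lambda$ at a point of $\Gr^\mu$ has exactly $\dim V_\lambda(\mu)$ simple modules;
\item $K(D^b(\cA_\ul)) \cong V_\ul$, and $\pi_*$ induces the projection $\bigotimes_k \Lambda_q^{i_k}(\C^m) \to V_\ul$.
\end{enumerate}
\end{Theorem}

\noindent{\bf Result \#2.} The clasp is push-pull along $\pi$.

\begin{Theorem}\label{thm:2}
The functor $\pi^*\pi_*$ has a kernel $\sP \in D^-(Y(\ui) \times Y(\ui))$ which is the limit of the tower $\dots \to \Theta^2 \to \Theta \to \one$. More precisely, there are a constant $C$ and compatible maps $\sP \to \Theta^\ell$ whose cones lie in cohomological degrees $\le C-2\ell$. The positive twists $\Theta^{-\ell}$ converge in $D^+$ to the dual kernel.
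\end{Theorem}

In the notation of \cite{C} this says that $C(\sP^+) = \pi^*\pi_*$. The case where one block has two entries and the others have one gives \cite[Conj. 11.6]{C}.

\begin{Corollary}\label{cor:sym}
Let $\ui = (1^n)$ be one block and let $\cM = \bigotimes_k \det(L_k/L_0)$. For every $m$ the clasp is $\cM \otimes p^*p_*(\cM^{-1} \otimes -)$. On the other hand, if $V_\lambda$ has a weight of multiplicity greater than one, then its clasp is not conjugate to $p^*p_*$ by any line bundle.
\end{Corollary}

For $m=2$ this is \cite[Conj. 11.8]{C}. The line bundle $\cM$ is a matter of normalization, and is needed already for two strands. Conjugation by $\cM$ is the change from the kernels of \cite{C} to those of \cite{CKL}; see the proof of \cite[Thm. 8.2]{C}.

\smallskip
\noindent{\bf Result \#3.} A {\em subquotient} of an algebra $C$ is an algebra $f(C/I)f$, where $I$ is an ideal and $f$ is an idempotent. Its simple modules are identified with the simple $C$-modules which are killed by $I$ but not by $f$.

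\begin{Theorem}\label{thm:3}
There is a coherent sheaf of algebras $\cA_{\lambda^1} * \dots * \cA_{\lambda^r}$ on $X(\sum_s \lambda^s)$ whose bounded derived category is equivalent to $D^b(\cA_\ul)$. It has a finite collection of subquotients such that:
\begin{enumerate}
\item every simple module, at every point, belongs to exactly one of them;
\item each is Morita equivalent to some $\cA_\nu$;
\item $\cA_\nu$ occurs with the multiplicity of $V_\nu$ in $V_\ul$.
\end{enumerate}
\end{Theorem}

\noindent{\bf Result \#4.} Let $t$ be a crossing, cup or cap labeled by dominant weights. Replace each label by its columns and let $\Psi(t)$ be the bounded kernel that \cite[Sect. 7]{C} attaches to this cable. We assign to $t$ the functor $\pi_* \Psi(t) \pi^*$.

\begin{Theorem}\label{thm:4}
These functors between the categories $D^-(\cA_\ul)$ define an invariant of framed oriented tangles. Braids act by equivalences of the bounded categories $D^b(\cA_\ul)$, and they induce the Reshetikhin-Turaev braiding on $V_\ul$, normalized as in \cite{C}.

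Suppose that a link $K$ is the plat closure of a braid $\beta$. Let $\cU, \cU'$ be the bounded complexes attached to the cups and to the reflected caps. Up to regrading, the coloured homology of \cite{C} is
$$\mathcal{H}_-(K) \cong \Ext^*_{\cA_\ul}(\cU', \beta\, \cU).$$
\end{Theorem}

For $m=2$ these are Ext groups between complexes of ordinary coherent sheaves on $X(\ul)$.

\section{Some preliminaries}

\subsection{Words}

A {\em word} is a composition of kernels $\E_k^{(r)}$ and $\F_k^{(r)}$. By \cite[Thm. 8.2]{C} these kernels satisfy the relations in \cite[Sect. 2.2]{C}. In particular the adjoints $\W^L, \W^R$ of a word $\W$ are shifts of words, and $\E_k^L = \F_k \la i_k - i_{k+1} - 1 \ra$ if $\E_k$ has source $\ui$. The word which moves an entry of $\ui$ past a zero is the identity kernel, so we insert and delete zeros freely.

The relations in \cite{C} which involve Rickard complexes are stated in a homotopy category of kernels. The next lemma transports them to the derived category.

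\begin{Lemma}\label{lem:conv}
Suppose that a composition of words, Rickard complexes and their inverses is homotopy equivalent to a single kernel $\W$ in homological degree $-j$. Then the composition of the convolutions is isomorphic to $\W[j]$.
\end{Lemma}
\begin{proof}
This composition has a finite filtration whose layers and connecting maps are the terms and differentials of the total complex. That complex is split exact outside degree $-j$. If its last term lies in degree $>-j$, then the last differential is split surjective, and the last two layers merge into one layer given by the kernel of this differential. The dual argument applies at the other end. Repeating this leaves only $\W[j]$.
\end{proof}

Each relation that we quote from \cite{C} takes this form once all crossings are moved to one side.

\subsection{Skew Howe duality}\label{sec:howe}

By \cite[Thm. 8.2]{C} we can identify $K(Y(\ui))$ with $\Lambda^\ui = \bigotimes_k \Lambda_q^{i_k}(\C^m)$. Words then act through $U_q(\mathfrak{sl}_N)$, by maps of $U_q(\mathfrak{gl}_m)$-modules.

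Fix blocks. A word is {\em inner} if it only uses indices $k$ such that $k$ and $k+1$ lie in the same block. Write $\uj < \ui$ if in each block the partition of $\uj$ has the same size as that of $\ui$ and is dominated by it, strictly so in some block. Let $R(\ui) \subset \Lambda^\ui$ be the sum of the images of all inner words $\uj \to \ui$ with $\uj < \ui$. Then
\begin{equation}\label{eq:R}
\Lambda^\ui/R(\ui) = V_\ul.
\end{equation}
It suffices to see this for one block. The module $V_\lambda$ does not occur in $\Lambda^\uj$ for $\uj < \ui$. If $\ui$ is weakly increasing, the images of the $F_k$ span the complement of $V_\lambda$ \cite[Lemma 6.3]{C}. The other orderings follow by applying braids.

Let $\cI \subset D^b(Y(\ui))$ be the thick subcategory generated by the images of the same words. We call an object {\em primitive} if it is killed by every inner word $\ui \to \uj$ with $\uj < \ui$.

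\subsection{Cotangent bundles}\label{sec:local}

Let $n = \sum i_k$, let $G = \GL_n$, and let $\cN$ be its nilpotent cone. Put
$$U(\ui) = \{(x, 0 = F_0 \subset \dots \subset F_N = \C^n) : xF_k \subset F_{k-1}, \ \dim F_k/F_{k-1} = i_k\}.$$
This is the cotangent bundle of a partial flag variety. It resolves the closure of a nilpotent orbit.

Let $Q = X((n))$ and let $\tilde Q$ be the frame bundle of $L/L_0$ over $Q$. A point of $\tilde Q$ gives an element $x \in \cN$, the action of $z$, and a map $\phi: \C^n \to \C^m$, the coefficient of $z^{-1}$. The point is recovered from the map $v \mapsto \sum_k \phi(x^k v) z^{-k-1}$. So $\tilde Q$ is open in $\cN \times \Hom(\C^n,\C^m)$, and we have maps
$$Q \xleftarrow{\ a\ } \tilde Q \xrightarrow{\ g\ } \cN$$
with $a$ a $G$-torsor and $g$ smooth. For every $\uj$ with sum $n$, the pullbacks of $Y(\uj)$ and $U(\uj)$ to $\tilde Q$ coincide. So do the correspondences and line bundles which define $\E_k^{(r)}$ and $\F_k^{(r)}$. This has the following consequences.
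\begin{itemize}
\item A $G \times \C^\times$-equivariant sheaf on $\cN$ or $U(\ui)$ {\em transfers} to a sheaf on $Q$ or $Y(\ui)$, which is equivariant for $\GL_m[[z]] \rtimes \C^\times$.
\item Words commute with $g^*$, $a^*$, $a_*$ and with tensoring by vector bundles on $Q$.
\item If $m=n$, then $U(\uj)$ is the open part of $Y(\uj)$ where $\phi$ is invertible. All our kernels are supported on fibre products over $Q$. Hence they restrict to $U$, together with their relations.
\end{itemize}

More generally, cut $\ui$ into {\em segments}, each a union of consecutive blocks. Let $G$, $\cN$ and $U(\ui)$ be the products over the segments, and let $Q$ be the convolution product. Convolution products are locally trivial, so $g$ is still smooth, and the above holds for words which stay within the segments. We need two cases: each block is a segment, or there is only one segment. We define $\cI$ and primitive objects on $U(\ui)$ as on $Y(\ui)$.

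\subsection{Equivariant algebras}\label{sec:alg}

Let $C$ be a $G \times \C^\times$-equivariant algebra which is finite over $\C[\cN]$. Its finitely generated graded modules satisfy Nakayama's lemma and the Krull-Schmidt theorem. If $\mathfrak r$ is its graded radical, then $C/\mathfrak r$ is finite dimensional and semisimple.

Every central idempotent of $C/\mathfrak r$ lifts to an invariant idempotent of $C$. Indeed, it is invariant because the group is connected, and the finite dimensional algebra $C^{G \times \C^\times}$ surjects onto $(C/\mathfrak r)^{G \times \C^\times}$.

\section{Powers of the full twist}\label{sec:twists}

Put $|\ui|^2 = \sum_k i_k^2$. Let $b(\ui)$ be the sum of $\min(i_k,i_l)$ over the pairs $k<l$ in a common block. Equivalently $b(\ui) = \sum_{s,a} \binom{\lambda^s_a}{2}$. If $\uj < \ui$, then $|\uj|^2 \ge |\ui|^2+2$ and $b(\uj) < b(\ui)$.

\begin{Lemma}\label{lem:commute}
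If $\W: \uj \to \ui$ is an inner word, then $\Theta \W \cong \W \Theta [d]\{-c\}$, where
$$d = |\uj|^2 - |\ui|^2, \qquad c = d + 2b(\ui) - 2b(\uj).$$
\end{Lemma}
\begin{proof}
The shifts are additive under composition. By the Krull-Schmidt theorem we may therefore assume that $\W$ is $\E_k$ or $\F_k$. Let $\T'_k = \T_k\{-\min(i_k,i_{k+1})\}$, and let $\Theta' = \Theta\{2b\}$ be the corresponding inverse twist. We must show that $\Theta' \W \cong \W \Theta' \la d \ra$.

Consider first two strands. If $\F$ has target $\ui$ with $h = i_2-i_1 \ge 0$, then two applications of \cite[Cor. 4.6]{C} give $\T^2 \F \cong \F \T^2 \la -2h-4 \ra [2]$. Here $d = 2h+2$ and $b(\ui)-b(\uj)=1$, so this is the claim. The same corollary covers the remaining letters with $d \ge 0$. Those with $d<0$ follow by taking adjoints.

In general the full twist is $\sigma_k^2$ times a braid in which strands $k$ and $k+1$ run in parallel. For the kernels $\T'$ this second factor commutes with $\E_k$ and $\F_k$, by the relations
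\begin{equation}\label{eq:fork}
\T'_k \T'_l \E_k \cong \E_l \T'_k \T'_l, \qquad \T'_k \T'_l \F_k \cong \F_l \T'_k \T'_l \qquad (|k-l|=1)
\end{equation}
of \cite[Cor. 7.3]{C}.
\end{proof}

\begin{Remark}
With three or more strands, $c$ can be larger than the value recorded in \cite[Prop. 5.4]{C}. For $(0,2,1) \to (1,1,1)$ we get $c=6$, the Casimir eigenvalue of the adjoint representation of $\mathfrak{sl}_3$. This does not affect the convergence proved there.
\end{Remark}

\begin{Lemma}\label{lem:cone}
The cone of $\theta$ is an iterated extension of shifts of inner words, each of which factors through some $\uj < \ui$.
\end{Lemma}
\begin{proof}
Suppose that $h = i_{k+1}-i_k \ge 0$, the other case being symmetric. The terms of $\T_k$ are shifts of $\F_k^{(h+s)}\E_k^{(s)}$. For $s>0$ these factor through $(i_k-s,i_{k+1}+s)$, which is a smaller weight. Moreover, $\E_k^{(h)}\F_k^{(h)}$ is the direct sum of $\one$ and of shifts of $\F_k^{(s)}\E_k^{(s)}$ with $s>0$ \cite[Lemma 4.1]{C}. So the map $u_k: \one \to \E_k^{(h)}\F_k^{(h)} \to \T_k^2$ has a cone of the required form.

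The map $u$ is a composition of maps $\beta u_k \beta'$, where $\beta$ and $\beta'$ are braids within the blocks. Hence $\Cone(u)$ has the required form, and so does its adjoint.
\end{proof}

We measure $\C^\times$-weights so that $\{-1\}$ raises them by one.

\begin{Proposition}\label{prop:est}
Let $\W: \uj \to \ui$ be an inner word with $\uj < \ui$.
\begin{enumerate}
\item There is a constant $C$ such that for all $\ell \ge 0$ the kernel $\Theta^\ell$ lies in degrees $\le C$, while $\Theta^\ell \W$ and $\Theta^\ell \Cone(\theta)$ lie in degrees $\le C-2\ell$.
\item For $M,N \in D^b(Y(\ui))$ the weights of $\Ext^*(M,\Theta^\ell N)$ are bounded below independently of $\ell$. If $N \in \cI$, they tend to $+\infty$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We use induction on the order $<$. By Lemma \ref{lem:commute} we have $\Theta^\ell \W \cong \W \Theta^\ell [d\ell]\{-c\ell\}$ with $c,d \ge 2$. Composing with a fixed bounded kernel changes upper bounds on degrees by a constant. So the bound for $\Theta^\ell$ in weight $\uj$ gives the bound for $\Theta^\ell \W$, and Lemma \ref{lem:cone} then gives the bound for $\Theta^\ell \Cone(\theta)$. Finally, $\Theta^\ell$ is an iterated extension of $\one$ and the kernels $\Theta^j \Cone(\theta)[-1]$ with $j<\ell$. This proves (i).

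The same induction proves (ii), using
$$\Ext^*(M,\Theta^\ell \W N') \cong \Ext^*(\W^L M, \Theta^\ell N')[d\ell]\{-c\ell\}.$$
Note that the second assertion in (ii) passes to cones and direct summands.
\end{proof}

Both lemmas and part (i) also hold on $U(\ui)$, by section \ref{sec:local}.

\section{Tilting bundles}\label{sec:tilt}

In this section there is one segment. A tilting bundle is a vector bundle which generates the derived category and has no higher self-extensions. It identifies the derived category with that of right modules over its endomorphism algebra, and so defines a t-structure.

\subsection{Full flags}

Let $D_k \subset U(1^n)$ be the divisor where $xF_{k+1} \subset F_{k-1}$. It is a $\bP^1$-bundle over $U_k = U(1,\dots,2,\dots,1)$. Let $Z_k$ be the reduced union of the diagonal and $D_k \times_{U_k} D_k$.

\begin{Theorem}[{\cite[Sect. 1.3--1.5]{BM}}]\label{thm:BM}
There is a $G \times \C^\times$-equivariant tilting bundle on $U(1^n)$, with $\cO$ as a summand, such that the following functors are right exact for its t-structure:
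\begin{enumerate}
\item the functors with kernels $\cO_{Z_k}$;
\item tensoring with $\cL^n$, for any globally generated line bundle $\cL$ on the flag variety.
\end{enumerate}
\end{Theorem}

This is the existence of the exotic t-structure. The listed functors are positive elements of the affine braid group, and $\cO$ is projective because global sections are t-exact. The bundle in \cite{BM} is ${\rm SL}_n$-equivariant, and the action extends to $G$ after decomposing by central characters.

Let $\cE$ be the tensor product of this bundle with $\cM = \bigotimes_k \det F_k$. Denote by $\s_a$ the word $\E: (a,0) \to (a-1,1)$, applied to any entry of a weight. Its left adjoint is $\s_a^L = \F \la a-1 \ra$. For two adjacent entries equal to $1$, the Rickard complex gives a triangle
\begin{equation}\label{eq:tri}
\T_k^{-1} \to \one \to \s_2 \s_2^L.
\end{equation}

In weight $(1^n)$ the kernel $\s_2$ is a line bundle on $D_k$ of degree $-2$ on the fibres. Ignoring gradings, it follows that $\cM^{-1} \s_2 \s_2^L \cM [-1]$ is the ideal sheaf of the diagonal in $D_k \times_{U_k} D_k$. This is the kernel of $\cO_{Z_k} \to \one$. By adjunction, the class of this extension is the unit multiplied by a function on $D_k$. The function vanishes nowhere, because $\cO_{Z_k}$ is cyclic. So $\cO_{Z_k} \cong \cM^{-1} \T_k^{-1} \cM$, and $\T_k^{-1}$ is right exact for the t-structure of $\cE$.

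\subsection{Partial flags}

Let $\sS: \ui \to (1^n)$ be the composition of the words $\s_a$ which splits every entry completely. Put $\cG_\ui = \sS^L \cE$ and $B_\ui = \End(\cG_\ui)$. In this section and the next we write
$$D^{\le 0} = \{N : \Ext^{>0}(\cG_\ui,N) = 0\} = \{N : \Ext^{>0}(\cE,\sS N) = 0\}.$$
The first part of the following result is essentially in \cite[Sect. 4]{BM}. We include a proof because we need the other two parts.

\begin{Proposition}\label{prop:tilt} $ $
\begin{enumerate}
\item $\cG_\ui$ is a shift of a $G \times \C^\times$-equivariant tilting bundle on $U(\ui)$.
\item Every $\T_k^{-1}$ preserves $D^{\le 0}$.
\item $\s_{a+1}$ is restriction of scalars along a surjection $B_{(\dots,a,1,\dots)} \to B_{(\dots,a+1,\dots)}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By (\ref{eq:fork}) we have $\sS \T_k^{-1} \cong \beta \sS$ up to an equivariant shift, where $\beta$ is a product of inverse generators in weight $(1^n)$. This proves (ii).

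By definition $\s_a$ preserves and reflects $D^{\le 0}$. We claim that $\s_a \s_a^L$, and hence $\s_a^L$, preserves $D^{\le 0}$. For $a=2$ this follows from (\ref{eq:tri}). In weight $(a,0,1)$ we have
$$\s_a^L \s_2 \s_2^L \s_a = \F_1 \E_2 \F_2 \E_1 \la a \ra \cong \E_2 \F_1 \E_1 \F_2 \la a \ra.$$
The two outer letters on the right only move a zero. In weight $(a,1)$ the word $\E_1\F_1$ is a summand of $\F_1\E_1$. Therefore
\begin{equation}\label{eq:summand}
\s_{a+1}\s_{a+1}^L \text{ is a direct summand of } \s_a^L \s_2 \s_2^L \s_a,
\end{equation}
and the claim follows by induction on $a$. In particular $\sS \sS^L \cE \in D^{\le 0}$.

We have $\s_a^L \s_a \cong \bigoplus_{j=0}^{a-1} \one \la 2j \ra$. So $\sS$ kills no nonzero object, and $\cG = \cG_\ui$ is a generator. Let $\cL$ be the $n$th power of an ample line bundle on the partial flag variety. It commutes with $\sS$, so Theorem \ref{thm:BM} gives
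$$\Ext^{>0}(\cG, \cG \otimes \cL^j) = \Ext^{>0}(\cE, (\sS\sS^L\cE) \otimes \cL^j) = 0 \qquad (j \ge 0).$$
Taking $j \gg 0$ shows that $\cG^\vee \otimes \cG$ has no cohomology sheaves in positive degrees. Hence each derived fibre of $\cG$ lies in a single degree, and $\cG$ is a shifted vector bundle. Taking $j=0$ completes (i).

For (iii) let $N = \cG_{(\dots,a,1,\dots)}$. Applying $\s_{a+1}^L$ gives the algebra map, and $\s_{a+1}$ is restriction along it. This map is $H^0$ of the unit $N \to \s_{a+1}\s_{a+1}^L N$, where cohomology refers to the tilting t-structure.

The fibre of $\s_a^L \s_a N \to \s_a^L \s_2 \s_2^L \s_a N$ is $\s_a^L \T_k^{-1} \s_a N$, which lies in $D^{\le 0}$. So this map is onto on $H^0$. Only the summand $N$ of its source contributes to $H^0$. By (\ref{eq:summand}) we obtain a map $N \to \s_{a+1}\s_{a+1}^L N$ which is onto on $H^0$. By adjunction it is the unit followed by an endomorphism. A surjective endomorphism of a noetherian module is bijective, so the unit is onto on $H^0$.
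\end{proof}

For several segments we let $\cG_\ui$ be the exterior product.

\section{The main Proposition}\label{sec:main}

Fix blocks and segments. Write $B = B_\ui$, and identify $D^b(U(\ui))$ with the derived category of graded $B$-modules.

\begin{Proposition}\label{prop:main}
There is a nonzero $G \times \C^\times$-invariant idempotent $e \in B$ such that:
\begin{enumerate}
\item an indecomposable graded projective module is primitive if and only if it is a shift of a summand of $eB$;
\item $B/BeB$ belongs to $\cI$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $\theta_\ell: \Theta^\ell \to \one$ be the $\ell$th power of $\theta$, and let $J_\ell$ be the image of $H^0(\Theta^\ell B) \to B$. By naturality it is a two-sided ideal.

The functor $\Theta$ is right exact, by Proposition \ref{prop:tilt}. Mapping a free module onto $H^0(N)$, we see that for any $N \in D^{\le 0}$ the image of $H^0(\Theta^\ell N) \to H^0(N)$ is $H^0(N)J_\ell$. Taking $N = \Theta^\ell B$ gives $J_{2\ell} = J_\ell^2$.

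By Proposition \ref{prop:est}, the cone of $\Theta^{\ell+1}B \to \Theta^\ell B$ lies in $D^{<0}$ for large $\ell$. So the ideals $J_\ell$ stabilize to an ideal $J$, and $J^2=J$.

The image of $J$ in $B/\mathfrak r$ is generated by a central idempotent. Lift it to an invariant idempotent $e$. Nakayama's lemma gives $eB = eJ$, so $e \in J$. The image of $J$ in $B/BeB$ is idempotent and lies in the radical, so it is zero. Thus $J = BeB$.

Let $P$ be an indecomposable summand of $eB$. Since $P = PJ$, the map $H^0(\Theta P) \to P$ is onto. As $P$ is projective, $\theta: \Theta P \to P$ splits. But $\Theta$ is an equivalence, so $\Theta P$ is indecomposable. Hence $\Theta P \cong P$.

Any bounded object $P$ with $\Theta P \cong P$ is primitive. Indeed, let $\W: \ui \to \uj$ be inner with $\uj < \ui$. For each $j$ and each bounded $N$, Proposition \ref{prop:est} gives
$$\Ext^j(\W P, N) \cong \Ext^j(P, \W^R N) \cong \Ext^j(P, \Theta^\ell \W^R N) = 0 \qquad (\ell \gg 0).$$
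Conversely, if a projective $P$ is primitive, then $\theta$ is invertible on $P$ by Lemma \ref{lem:cone}. So $P = PJ$, and $P$ is a quotient of a sum of shifts of $eB$. This proves (i).

Choose $\ell$ with $J_\ell = J$ and put $N = \Cone(\Theta^\ell B \to B)$. Then $N \in \cI \cap D^{\le 0}$ and $H^0(N) = B/J$. By right exactness and Proposition \ref{prop:est},
$$H^0(\Theta^k(B/J)) = H^0(\Theta^k N) = 0 \qquad (k \gg 0).$$
Hence $\theta_k: \Theta^k(B/J) \to B/J$ is zero. So $B/J$ is a summand of the cone of this map, which lies in $\cI$. This proves (ii).

Finally, objects of $\cI$ vanish over the open orbit. So $B \notin \cI$ and $e \ne 0$.
\end{proof}

Let $\cT$ be the summand of $\cG_\ui$ cut out by $e$, shifted so that it is a vector bundle. An exterior product of nonzero objects is primitive exactly when its factors are. So for several segments we may take $\cT$ to be the exterior product of the bundles for the segments.

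\begin{Lemma}\label{lem:order}
If $k$ and $k+1$ lie in one block, then $\T_k$ induces an equivariant $\C[\cN]$-linear Morita equivalence between the algebras $eBe$ for $\ui$ and for $s_k \cdot \ui$.
\end{Lemma}
\begin{proof}
Let $P$ be a primitive projective. The proof of Lemma \ref{lem:cone} shows that $\T_k P \cong \T_k^{-1}P$. It also shows that $\T_k P$ is given by the single word $\F_k^{(h)}$ or $\E_k^{(-h)}$, which is equivariant and linear over $\cN$. In particular $\T_k P$ is primitive.

By Proposition \ref{prop:tilt} we have $\T_k^{-1}P \in D^{\le 0}$, and $\Hom(\T_k P, N) = \Hom(P,\T_k^{-1}N) = 0$ for $N \in D^{<0}$. So $\T_k P$ is projective. By symmetry $\T_k$ is an equivalence between the two categories of primitive projectives.
\end{proof}

\section{Geometric clasps}\label{sec:clasps}

Transfer $\cG_\ui$ and $\cT$ to $Y = Y(\ui)$. Transfer $B$, $eBe$ and $BeB$ to sheaves $\cB$, $\cA$ and $\cJ$ on $Q$. When each block is a segment, $\cA$ is $\cA_\ul$. When there is one segment, we {\em define} $\cA_{\lambda^1} * \dots * \cA_{\lambda^r}$ to be $\cA$. In both cases we write $p$ for the map $Y \to Q$ and define $\pi_*$ as before.

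By flat base change $Rp_*\cE nd(\cT) = \cA$ and $D^-(Y) \cong D^-(\cB)$. Under this equivalence $\pi_*$ becomes, up to a shift, the Serre quotient functor $N \mapsto Ne$. So $\pi_*\pi^*$ is the identity, and $\pi_*: D^b(Y) \to D^b(\cA)$ is essentially surjective. The same holds after taking the product with a smooth projective $\C^\times$-variety $S$.

\subsection{Convergence}

\begin{Proposition}\label{prop:global}
Let $N \in D^-(S \times Y)$.
\begin{enumerate}
\item If $N$ is in the image of $\pi^*$, then $N$ is primitive. In particular $\theta: \Theta N \to N$ is invertible.
\item If $\pi_* N = 0$, then $\Theta^\ell N$ lies in degrees $\le C-2\ell$ for some constant $C$.
\end{enumerate}
\end{Proposition}
\begin{proof}
We may forget the equivariance. Let $\cV$ range over finite sums of line bundles on $S \times Q$. An object in the image of $\pi^*$ is represented by a bounded above complex with terms $p^*\cV \otimes \cT$. These terms are primitive by Proposition \ref{prop:main} and section \ref{sec:local}. Words have finite amplitude, so (i) follows.

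For (ii), let $N_0 \in D^b(U(\ui))$ correspond to $B/BeB$. The functor $\Phi_\cV = p^*\cV \otimes a_* g^*(-)$ takes values in quasi-coherent complexes on $S \times Y$. It is exact for the standard t-structures and commutes with inner words.

By Proposition \ref{prop:main}, $N_0$ is a summand of an iterated extension of finitely many objects $\W N'$, with $\W: \uj \to \ui$ inner and $\uj < \ui$. So Proposition \ref{prop:est} shows that $\Theta^\ell \Phi_\cV N_0$ lies in degrees $\le C-2\ell$, where $C$ does not depend on $\cV$. Since $G$ is reductive, the map $\cO \to a_*\cO$ splits. Hence the $\cB$-module $\cV \otimes \cB/\cJ$ is a summand of $\Phi_\cV N_0$, and it satisfies the same bound.

Every coherent $\cB/\cJ$-module has a left resolution by such modules. For fixed $\ell$ the functor $\Theta^\ell$ has finite amplitude, so the bound holds for all coherent $\cB/\cJ$-modules, with the same $C$. If $\pi_* N = 0$, then the cohomology modules of $N$ are of this kind, and they vanish in large degrees. This proves (ii).
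\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Take $S=Y$ and let $\sP = \pi^*\pi_*\one$. By base change and the projection formula, this kernel induces $\pi^*\pi_*$. Let $\sC$ be the cone of $\sP \to \one$, and consider the triangle
$$\Theta^\ell \sP \to \Theta^\ell \to \Theta^\ell \sC.$$
By Proposition \ref{prop:global}, $\theta_\ell$ identifies the first term with $\sP$, and the last term lies in degrees $\le C-2\ell$. The resulting maps $\sP \to \Theta^\ell$ are compatible, by naturality of $\theta$.

Passing to right adjoint kernels is a duality of finite amplitude, and it takes $\theta$ to $u$. This gives the statement for positive twists.
\end{proof}

If $N \in D^b(Y)$ and $\pi_*N=0$, then $\theta_\ell: \Theta^\ell N \to N$ vanishes for large $\ell$ for degree reasons. So $N$ is a summand of its cone, and $N \in \cI$. The converse follows from Proposition \ref{prop:global}(i) by adjunction. Thus
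\begin{equation}\label{eq:ker}
\cI = \{N \in D^b(Y) : \pi_* N = 0\}.
\end{equation}

\subsection{Grothendieck groups}

Suppose that there is one segment. For a dominant weight $\mu$, let $x_\mu$ be the lattice $\bigoplus_a z^{-\mu_a}\C[z]$. Let $K_\mu(\ui)$ be the group $K$ of complexes on $Y(\ui)$ supported over $x_\mu$. It has a basis given by the simple $\cB$-modules at $x_\mu$, since each of these has a grading which is unique up to shift.

The same modules form a basis of the non-equivariant Grothendieck group of $p^{-1}(x_\mu)$. This fibre is paved by affine spaces \cite{H}. So $\dim K_\mu(\ui)$ is its Euler characteristic, which is the number of points fixed by the diagonal torus of $\GL_m$. This number is $\dim \Lambda^\ui(\mu)$. A finite dimensional $U_q(\mathfrak{sl}_N)$-module is determined by its character. We may therefore fix isomorphisms $K_\mu(\ui) \cong \Lambda^\ui(\mu)$ compatible with all words.

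\begin{Proposition}\label{prop:K}
The classes of objects of $\cI$ span $R(\ui) \subset K(Y)$. The simple $\cB$-modules at $x_\mu$ which are killed by $e$ span $R(\ui)(\mu) \subset K_\mu(\ui)$.
\end{Proposition}
\begin{proof}
In both cases the span contains the stated subspace, by (\ref{eq:ker}). Conversely let $N \in \cI$. By Lemma \ref{lem:cone}, the difference $[N] - [\Theta^\ell N]$ lies in that subspace. Let $v$ be the class of $\{-1\}$. Subspaces of a finite dimensional $\C(v)$-vector space are $v$-adically closed, so it suffices to show that $[\Theta^\ell N] \to 0$.

In the first case the Euler form on $K(Y)$ is nondegenerate, since $Y$ is an iterated Grassmannian bundle. The pairing of $[\Theta^\ell N]$ with any class tends to zero, by Proposition \ref{prop:est}(ii).

In the second case the coordinates of $[\Theta^\ell N]$ are signed graded multiplicities of simple modules in $\Ext^*(\cG_\ui,\Theta^\ell N)$. They tend to zero by the same proposition.
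\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The canonical bundle of $U(\ui)$ is trivial, and $\cE nd(\cT)$ is self-dual with no higher cohomology. By Grothendieck duality, $eBe$ is Cohen-Macaulay over the orbit closure. Hence $\cA_\lambda$ is Cohen-Macaulay. Independence of the ordering of $\ui$ is Lemma \ref{lem:order}.

The simple $\cA$-modules are the simple $\cB$-modules not killed by $e$. The Grothendieck group of a Serre quotient is the quotient by the classes of the objects killed. So (i) and (ii) follow from Proposition \ref{prop:K}, together with (\ref{eq:R}) and (\ref{eq:ker}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
The line bundle $\cM$ is a summand of $\cE$. It has degree $-1$ on the fibres of $D_k \to U_k$, so $\s_2^L \cM = 0$. By (\ref{eq:tri}) we get $\Theta \cM \cong \cM$, so $\cM$ is primitive.

Apply Theorem \ref{thm:1}(i) with $m=n$ and $\mu = (1^n)$. It shows that $eBe$ has only one graded simple module up to shift. So $\cM$ is the only primitive indecomposable projective, and up to Morita equivalence we may take $\cT = \cM$. Since $\cN$ is normal, this gives $\cA = \cO$ for every $m$.

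Now suppose that the clasp for $\lambda$ is conjugate to $p^*p_*$ by a line bundle $\cL$. Then $\cT \cong \cL \otimes p^*\cV$ for some $\cV \in D^-(X(\lambda))$. Comparing derived fibres shows that $\cV$ is a vector bundle. So $\cA_\lambda = \cE nd(\cV)$ has one simple module at each point, and all weight multiplicities of $V_\lambda$ equal one.
\end{proof}

\section{The decomposition theorem}\label{sec:decomp}

We now prove Theorem \ref{thm:3}. By (\ref{eq:ker}), the categories $D^b(\cA_\ul)$ and $D^b(\cA_{\lambda^1} * \dots * \cA_{\lambda^r})$ are both the Verdier quotient $D^b(Y)/\cI$. This gives the first assertion.

For the rest we work over $\cN$, with one segment and $m=n$. Ideals, idempotents and Morita equivalences are understood to be equivariant and $\C[\cN]$-linear. The result then transfers to every $m$, and the pieces for which $\nu$ has more than $m$ rows become zero.

Write $C_\ul = eB_\ui e$. Up to Morita equivalence it depends only on $\ul$, by Lemma \ref{lem:order}. It is a prime ring, being torsion free over a domain and generically a matrix algebra. We write $\Irr C$ for the set of all simple $C$-modules.

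\subsection{Subquotients and strata}

\begin{Lemma}\label{lem:subq}
Let $C'$ and $C''$ be subquotients of $C$. Suppose that $C''$ is prime and that $\Irr C'' \subset \Irr C'$. Then $C''$ is Morita equivalent to a subquotient of $C'$ with the same simple modules.
\end{Lemma}
\begin{proof}
Write $C' = f'(C/I')f'$ and $C'' = f''(C/I'')f''$. The image of $f''I'f''$ in $C''$ kills all simple modules. Since $C''$ is finite over $\C[\cN]$, this ideal is nilpotent, and hence zero. So we may assume that $I' \subset I''$. Put $\bar C = C/I''$.

A graded simple $\bar C$-module which is not killed by $f''$ is not killed by $f'$. By section \ref{sec:alg} there is an idempotent $f \in f'\bar C f'$ which is nonzero on exactly the same graded simple modules as $f''$. Then $f\bar C$ and $f''\bar C$ have the same indecomposable summands up to shift. So $f''\bar C f$ is a Morita bimodule between $C''$ and $f \bar C f$.
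\end{proof}

By Proposition \ref{prop:K}, the simple $C_\ul$-modules over $x_\mu$ form a basis of $V_\ul(\mu)$. Say that a $G$-stable set $Z \subset \Irr C_\ul$ {\em spans} a submodule $M \subset V_\ul$ if its members over $x_\mu$ span $M(\mu)$ for every dominant $\mu$. If $Z' \subset Z$ span $M' \subset M$, we call $Z \setminus Z'$ a {\em stratum of type} $M/M'$.

Unions and intersections of sets span sums and intersections of submodules. So the intersection of strata of types $M_1/M_1'$ and $M_2/M_2'$ is a stratum of type
\begin{equation}\label{eq:zass}
(M_1 \cap M_2)/(M_1' \cap M_2 + M_1 \cap M_2').
\end{equation}
This is a subquotient of both types. In particular, a stratum of irreducible type is either contained in or disjoint from any other stratum.

The functors $\s_a$ and $\T_k$ induce maps of $U_q(\mathfrak{gl}_m)$-modules. So the inclusions of simple modules given by Proposition \ref{prop:tilt}(iii), and the bijections given by Lemma \ref{lem:order}, preserve strata. By Proposition \ref{prop:K}, the set $\Irr C_\ul$ is a stratum of type $V_\ul$ in $\Irr B_{(1^n)}$.

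\subsection{The Pieri rule}

Let $V$ be the standard representation. Write $C(\lambda;s)$ for $C_\ul$ when $\ul$ consists of $\lambda$ followed by $s$ single boxes.

\begin{Lemma}\label{lem:pieri}
Let $s \ge 1$, and let $\nu$ range over the partitions obtained by adding a box to $\lambda$. Each $C(\nu;s-1)$ is Morita equivalent to a subquotient of $C(\lambda;s)$. The resulting inclusions of simple modules preserve strata and partition $\Irr C(\lambda;s)$.
\end{Lemma}
\begin{proof}
Suppose that the box is added to a column of length $a \ge 0$. Order the columns of $\lambda$ as $\ui = (\ui',a)$. By Proposition \ref{prop:tilt}(iii), both algebras are subquotients of $B_{(\ui',a,1^s)}$. Every submodule below should be tensored with $V^{\otimes (s-1)}$, which we omit.

Inside $\Lambda^\ui \otimes V$ consider the submodules
$$R = R(\ui) \otimes V, \qquad M = \Lambda^{(\ui',a+1)}, \qquad M' = R(\ui',a+1).$$
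The complement of $\Irr C(\lambda;s)$ spans $R$, and $\Irr C(\nu;s-1)$ has type $M/M' = V_\nu$.

Expand the highest weight vector of $M$ in the standard basis $v_1,\dots,v_m$ of the last factor $V$. The coefficient of $v_{a+1}$ is a nonzero multiple of the highest weight vector of $\Lambda^\ui$. So the highest weight vector of $M$ is not in $R$. Since $V_\nu$ occurs only once in $M$, we get $R \cap M \subset M'$. This says that $\Irr C(\nu;s-1) \subset \Irr C(\lambda;s)$, so Lemma \ref{lem:subq} applies.

We obtain strata in $\Irr C(\lambda;s)$ whose types are subquotients $V_\nu$ of $V_\lambda \otimes V$. For distinct $\nu$ the module (\ref{eq:zass}) vanishes, so these strata are disjoint. They exhaust the simple modules over each $x_\mu$, because $V_\lambda \otimes V \cong \bigoplus_\nu V_\nu$.
\end{proof}

Apply the lemma repeatedly, starting from $B_{(1^n)} = C((1);n-1)$. This partitions $\Irr B_{(1^n)}$ into strata of irreducible types $V_\nu$. Each of them is the set of simple modules of a subquotient Morita equivalent to $C_\nu$.

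The stratum $\Irr C_\ul$ is a union of some of these strata. By Lemma \ref{lem:subq}, each of those comes from a subquotient of $C_\ul$. Counting simple modules over each $x_\mu$ shows that the characters of their types add up to the character of $V_\ul$. This determines the multiplicities and completes the proof of Theorem \ref{thm:3}.

\section{Tangle invariants}\label{sec:tangles}

It remains to prove Theorem \ref{thm:4}. We cable a dominant weight by its columns in increasing order. This convention is compatible with cups and caps, which reverse the order and replace $i_k$ by $m-i_k$. By \cite[Prop. 7.9]{C} and Lemma \ref{lem:conv}, the kernels $\Psi$ define an invariant of the cabled framed tangle.

\subsection{Sliding clasps}

Let $\Theta_s$ be the inverse twist on block $s$ alone. Let $\sP_s$ be its limit and $\sC_s = \Cone(\sP_s \to \one)$. Since $\pi_*\pi^*$ is the identity, we have $\sP_s\sC_s = \sC_s\sP_s = 0$. So $\sP_s$ is idempotent, and $\Theta_s^\ell \sC_s$ and $\sC_s \Theta_s^\ell$ tend to zero. Here a sequence tends to zero if its top cohomological degree tends to $-\infty$.

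\begin{Lemma}\label{lem:slide}
Let $\cK$ be a bounded above kernel. In the hypotheses below we allow an equivariant shift.
\begin{enumerate}
\item If $\Theta_s \cK \cong \cK \Theta_t$, then $\sP_s \cK \cong \cK \sP_t$.
\item If $\Theta_s \cK \cong \Theta_t \cK$, then $\sP_s \cK \cong \sP_t \cK$. The same holds with the twists on the right.
\item The $\sP_s$ commute, and $\sP \cong \prod_s \sP_s$.
\end{enumerate}
\end{Lemma}
\begin{proof}
In (i), the cone of $\sP_s \cK \sP_t \to \sP_s \cK$ is $\sP_s \cK \sC_t$. In any fixed degree it agrees with $\Theta_s^\ell \cK \sC_t \cong \cK \Theta_t^\ell \sC_t$ for large $\ell$, so it vanishes. In the same way $\sP_s \cK \sP_t \to \cK \sP_t$ is invertible.

Applying (i) twice shows that $\sP_s$ commutes with $\Theta_t$ and with $\sP_t$. In (ii), the kernel $\sC_t \sP_s \cK$ is approximated by $\sC_t \Theta_t^\ell \cK$, so it vanishes. Hence $\sP_s\cK \cong \sP_t\sP_s\cK$, and by symmetry this is also $\sP_t\cK$.

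For (iii) let $\sP' = \prod_s \sP_s$. Since $\Theta^\ell \sC_s$ tends to zero, we have $\sP\sC_s=0$, and so $\sP\sP' \cong \sP$. Since $\Theta\sP' \cong \sP'$, we have $\sC\sP' \cong \sC\Theta^\ell\sP'$, which tends to zero. So also $\sP\sP' \cong \sP'$.
\end{proof}

The functor attached to a tangle diagram is $\pi_* \Psi' \pi^*$, where $\Psi'$ is the kernel of the cable with $\sP$ inserted at every level. A full twist slides along its cable through crossings, cups and caps, without any Reidemeister I move. The normalizations of crossings in \cite{C} become equivariant shifts after convolution. So by Lemma \ref{lem:slide}, clasps slide as well.

Since clasps are idempotent, we may keep just one on each component, in any position. Each elementary isotopy can then be performed away from the clasps. This proves invariance.

For a braid or a cup $t$, sliding gives $(\pi_*\Psi(t)\pi^*)\pi_* \cong \pi_*\Psi(t)$. Since $\pi_*$ is essentially surjective on bounded categories, these functors preserve $D^b$. The same formula and Theorem \ref{thm:1}(ii) show that a braid acts on $V_\ul$ by the map induced from its cable. This is the Reshetikhin-Turaev braiding \cite[Sect. 7]{C}.

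\subsection{Link homology}

Let $M, M'$ be the cabled cup objects, so that $\cU = \pi_* M$ and $\cU' = \pi_* M'$. By Theorem \ref{thm:2}, for fixed $j$ and large $\ell$ we have
$$\Ext^j_{\cA_\ul}(\cU',\beta\,\cU) \cong \Ext^j(\sP M', \Psi(\beta)M) \cong \Ext^j(M', \Theta^{-\ell}\Psi(\beta)M).$$
Caps are adjoint to cups up to a fixed shift. So the last group is the cohomology of the kernel attached to the cable of $K$ with $\ell$ full twists inserted in each block.

This kernel is a convolution of the complex which \cite{C} assigns to the same link. The terms of that complex are sums of spaces $\C\la k \ra$. In a given $\C^\times$-weight they all lie in the same cohomological degree, so the spectral sequence of the convolution has only one row. The two therefore have the same cohomology, after the regrading $\la 1 \ra = [1]\{-1\}$.

By the definition of the clasps in \cite{C}, these groups stabilize in each bidegree to $\mathcal{H}_-(K)$ as $\ell \to \infty$. This completes the proof of Theorem \ref{thm:4}.

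\section{An example: the adjoint representation}

Let $\ui = (1,m-1)$, so that $V_\lambda$ is the adjoint representation of $\mathfrak{sl}_m$ and $U(\ui) = T^\star\bP^{m-1}$. The proof of Theorem \ref{thm:2} works for any equivariant tilting bundle with a primitive summand such that $B/BeB \in \cI$. Here we can use the well known tilting bundle $\bigoplus_{j=0}^{m-1}\cO(-j)$.

The only smaller weights are $(0,m)$ and $(m,0)$. Every word to them is a sum of shifts of $\E$, up to moving the zero. The functor $\E$ takes cohomology of the restriction to the zero section, so $\cT = \bigoplus_{j=1}^{m-1}\cO(-j)$ is primitive.

The algebra $\End(\cO)$ is generated by the matrix entries of $x$, and these factor through $\cO(-1)$. So $B/BeB = \C$. The corresponding object is $\cO_{\bP^{m-1}}(-m)[m-1]$, which is a shift of $\F(\C)$.

Thus the adjoint clasp is the projection onto the subcategory generated over $X(\lambda)$ by the line bundles $(L_1/L_0)^j$ with $1 \le j \le m-1$. Their endomorphism algebra is a matrix algebra over the open orbit. It has $m-1$ simple modules at the singular point, which account for the zero weight space. The functor $p^*p_*$ retains only one line bundle, and this explains its failure for $m>2$.

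\section{Final remarks}

\subsection{The functor $p^*p_*$}

Cautis also asked for a representation theoretic meaning of $p^*p_*$ when $m>2$ \cite[Sect. 11.3]{C}. Corollary \ref{cor:sym} gives a partial answer. The splitting word $\sS: \ui \to (1^n)$ pulls back to a bundle of flag varieties, pushes forward to $Y(1^n)$, and tensors with a line bundle $\cL$. Here $\cL$ is a product of powers of the $L_k/L_{k-1}$. Hence $p_*$ on $Y(\ui)$ is $p_*(\cL^{-1} \otimes \sS(-))$.

It follows that $p^*p_*$ is the projection along the kernel of $\sP \circ (\cM \otimes \cL^{-1}) \circ \sS$, where $\sP$ is the clasp for $\mathrm{Sym}^n V$. So $p^*p_*$ is determined by words together with the tautological line bundles, that is, by the action of the loop algebra.

\subsection{Other types}

Our results are confined to type A, because section \ref{sec:local} has no analogue for other groups. The construction of $e$ in section \ref{sec:main} is formal, however. It needs only a tilting bundle for which the twist is right exact, and the estimates of Proposition \ref{prop:est}.

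We expect that the restriction of $\cA_\lambda$ to a transversal slice is Morita equivalent to a cylindrical KLRW algebra \cite{W2} with a single red strand labeled $\lambda$. We have not proved this. It would indicate how to define $\cA_\lambda$ in all simply laced types.

\end{document}
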